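\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=15cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\title[Hyperbolic polyhedra and their dihedral angles]{Convex polyhedra in hyperbolic space are determined by their dihedral angles}
\author{Claude}
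\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two convex polyhedra of finite volume in $\HH^3$ with the same combinatorics and the same dihedral angles are congruent. This proves the hyperbolic Stoker conjecture, with no restriction on the valence of the vertices or on the size of the angles. In particular, the dihedral angles are global coordinates on the space of compact polyhedra of a given combinatorial type.

The proof rests on an integral formula in the Klein model, which gives a rigidity estimate that stays uniform when edges and faces collapse, and on a degree count for a relaxed problem in which such collapses are allowed.
\end{abstract}

\maketitle

\tableofcontents

\section{Results and motivations}

\subsection{Dual metrics and dihedral angles}

There are two classical ways to describe a compact convex polyhedron in $\HH^3$ by data on its boundary. Alexandrov \cite{Ale} showed that it is determined by its induced metric. Hodgson and Rivin \cite{HR} showed that it is determined by its dual metric, the polyhedral form of the third fundamental form. Schlenker \cite{Sch26} recently proved statements of both kinds for smooth equivariant surfaces of higher genus, by combining an integral formula, a properness statement and a degree count. He also explained how prescribing the dihedral angles of an ideal polyhedral surface arises as a limit of the dual problem.

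We are concerned here with the difference between the dual metric and the dihedral angles. The dual metric is obtained by gluing one convex spherical polygon for each vertex, and the side lengths of this polygon are the exterior dihedral angles at the vertex. The polygon is a hemisphere for an ideal vertex and a triangle for a trivalent vertex, so in those cases it is determined by the angles. At a finite vertex with $k\geq4$ edges it depends on $k-3$ further parameters. The assertion that the dihedral angles nevertheless determine the polyhedron is the hyperbolic form of a problem posed by Stoker \cite{Sto} in 1968. It is known as the hyperbolic Stoker conjecture, see \cite{Sch00,MM,Bel}.

\subsection{Main results}

\begin{theorem}\label{tm:main}
Let $P$ and $P'$ be convex polyhedra of finite volume in $\HH^3$. Every combinatorial equivalence between $P$ and $P'$ which preserves the dihedral angles is induced by an isometry of $\HH^3$.
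\end{theorem}

The vertices can be finite or ideal, and of any valence. The main case is that of compact polyhedra.

\begin{corollary}\label{cr:main}
Fix a combinatorial type of polyhedra with $m$ edges. The dihedral angles define a diffeomorphism from the space of labelled compact convex polyhedra of this type in $\HH^3$, considered up to isometry, onto an open subset of $(0,\pi)^m$.
\end{corollary}

We do not describe this open set, which need not be convex \cite{Dia}.

\subsection{Earlier work and special cases}

Theorem \ref{tm:main} is due to Andreev \cite{And} for compact polyhedra with non-obtuse angles, to Hodgson and Rivin \cite{HR} for compact polyhedra with trivalent vertices, and to Rivin \cite{Riv} for ideal polyhedra. Bao and Bonahon \cite{BB} treated hyperideal polyhedra. Convex cores, whose boundaries have no vertices, are also determined by their bending, see \cite{DS} for convex co-compact manifolds and \cite{PSS} for anti-de Sitter spacetimes.

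For general compact polyhedra, infinitesimal rigidity was proved by Mazzeo and Montcouquiol \cite{MM}. Montcouquiol \cite{Mon} and Weiss \cite{Wei13} showed that the dihedral angles are local coordinates. Those proofs use elliptic theory on the double of the polyhedron, a cone-manifold with cone angles less than $2\pi$. The global rigidity theorems for cone-manifolds \cite{Koj,Wei07} require cone angles at most $\pi$. To our knowledge, the global statement for polyhedra was known only conditionally: Belletti \cite{Bel} derived it from a volume conjecture for quantum invariants of planar graphs.

The sign of the curvature matters. The spherical analog of Theorem \ref{tm:main} is false \cite{Sch00}. In Euclidean space the dihedral angles can only determine the face angles, and Wang and Xie \cite{WX} obtained this using Dirac operators.

\subsection{Sketch of the proofs}

One would like to deform $P$ and $P'$, keeping their angles equal, until uniqueness is known. But edges and faces collapse along the way, possibly at different times for the two polyhedra. We therefore allow the exterior angle $\alpha_e$ of an edge to be smaller than its prescribed value $\theta_e$ when the edge has length zero. We regularize this condition as
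\begin{equation}\label{eq:relaxed}
M_e\,(\cos\alpha_e-\cos\theta_e)=\eps\qquad\text{for every edge }e~.
\end{equation}
Here $M_e$ is a weighted length of $e$. It is an entry of the Hessian of the Euclidean volume in the Klein model, so it depends on the base point chosen as the center of the model. The unknown is a trivalent polyhedron, whose combinatorics is obtained by truncating all vertices and all edges of $P$.

\subsubsection{Infinitesimal rigidity}

Up to an isometry and one scalar correction, the sum of the products of the variations of $M_e$ and of $\cos\alpha_e$ is the integral over the polyhedron of a quadratic form (Proposition \ref{pr:identity}). This form is positive definite exactly inside the Klein ball. This gives a short proof of the local theorem. More importantly, it gives an estimate which does not degenerate when edges and faces become small. It follows that, for small $\eps$, all solutions of \eqref{eq:relaxed} of bounded shape are non-degenerate and have the same sign.

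\subsubsection{Properness}

Equation \eqref{eq:relaxed} keeps the combinatorics from degenerating as long as the Euclidean volume is bounded below. To obtain such a bound we add three equations, which select the base point. They are built from a $1$-Lipschitz map of degree $\pm1$ from the dual surface of $P$ to the round sphere. The resulting system has a degree, which does not depend on $\theta$ and which counts solutions without cancellation.

\subsubsection{The degree}

When all $\theta_e$ lie in $(\pi/2,2\pi/3)$ no edge can collapse, and the degree is at most one by the trivalent case. For another choice of $\theta$ there are solutions close to $P$ and solutions close to $P'$. They must coincide, and the theorem follows.

\medskip

Several tools come from elsewhere. The spectral properties of the matrix $(M_e)$ go back to Minkowski and Alexandrov, and were related to the Colin de Verdi\`ere invariant by Lov\'asz \cite{Lov} and Izmestiev \cite{Izm}. The use of a Neumann problem in Lemma \ref{lm:reilly} follows Reilly \cite{Rei}. The choice of the base point and Lemma \ref{lm:winter} adapt an argument of Winter \cite{Win} on Euclidean polytopes. Equation \eqref{eq:relaxed} is modelled on the central path of interior point methods \cite{KMNY}.

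\section{Background}

\subsection{Conventions}

We write vectors of $\R^{3,1}$ as $(a,t)\in\R^3\times\R$, with $\langle(a,t),(a',t')\rangle=a\cdot a'-tt'$. We identify $\HH^3$ with the open unit ball $\B\subset\R^3$, the point $z$ corresponding to $(z,1)/\sqrt{1-|z|^2}$. The norm $|\cdot|$ is always Euclidean, while $d$ and $\diam$ are hyperbolic. For two matrices, $A:B=\sum_{i,j}A_{ij}B_{ij}$.

A \emph{polytope} is a compact set with non-empty interior of the form
$$ Q=\{z\in\R^3~|~a_i\cdot z\leq t_i\ \text{for all }i\}~, $$
where the inequalities define distinct $2$-dimensional faces $F_i$. It is \emph{simple} if all its vertices are trivalent. We set $n_i=(a_i,t_i)$ and $G_{ij}=\langle n_i,n_j\rangle$. We denote by $a^1,a^2,a^3,t$ the vectors formed by the coordinates of the $n_i$. If $F_i\cap F_j$ is an edge $e$, we use $e$ and $ij$ interchangeably as indices.

A \emph{polyhedron} is a polytope contained in $\bar\B$, that is, a convex hyperbolic polyhedron of finite volume. It is \emph{compact} if it lies in $\B$. For polyhedra we normalize $G_{ii}=1$. Then $G_e=\cos\alpha_e$, where $\alpha_e\in(0,\pi)$ is the exterior dihedral angle. The $n_i$ span $\R^{3,1}$, so the full matrix $G$ determines the labelled polyhedron up to isometry.

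If all edges of a polytope meet $\B$, the sum of the $\alpha_e$ at a vertex is less than, equal to, or larger than $2\pi$, according as the vertex is inside, on, or outside the unit sphere. This is the Gauss--Bonnet formula for its link.

\subsection{The volume and its derivatives}

For a smooth function $w$, let $V^w=\int_Qw\,dz$. It is a $C^2$ function of $(n_i)$, smooth if $Q$ is simple. With Euclidean measures on faces and edges,
\begin{equation}\label{eq:first}
\frac{\partial V^w}{\partial t_i}=A_i^w:=\frac1{|a_i|}\int_{F_i}w~,\qquad
\frac{\partial V^w}{\partial a_i^k}=-A_i^{z_kw}~.
\end{equation}
Let $M^w_{ij}=\partial^2V^w/\partial t_i\partial t_j$, and let $M^w(\cdot,\cdot)$ be the associated bilinear form. For $i\neq j$, $M^w_{ij}$ equals $|a_i\times a_j|^{-1}\int_ew$ if $F_i\cap F_j$ is an edge $e$, and vanishes otherwise. Translating $Q$ by $u$ replaces $t_i$ by $t_i+a_i\cdot u$, and a homothety multiplies $t$ by a constant. Differentiating along those motions gives
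\begin{align}
\sum_iA^w_ia_i&=V^{\nabla w}~, & \sum_iA_i^wt_i&=V^{3w+z\cdot\nabla w}~,\label{eq:A}\\
\sum_jM^w_{ij}a_j&=A_i^{\nabla w}~, & \sum_jM^w_{ij}t_j&=A_i^{2w+z\cdot\nabla w}~.\label{eq:M}
\end{align}
We omit the superscript when $w=1$. Thus $V$ is the Euclidean volume, and
\begin{equation}\label{eq:w1}
\sum_iA_in_i=(0,3V)~,\qquad \sum_jM_{ij}n_j=(0,2A_i)~,\qquad M(t,t)=6V=-M:G~.
\end{equation}
For a polyhedron, $|a_i|\geq1$, and therefore $\sum_iA_i\leq4\pi$.

\subsection{Changing the base point}

Let $Q$ be a compact polyhedron with $m$ edges. Let $\ell_e$ be the Euclidean length of the edge $e=ij$, and $p$ the Euclidean distance from $0$ to the line containing it. Then $\sin^2\alpha_e=|a_i\times a_j|^2(1-p^2)$ and $\ell_e\leq2\sqrt{1-p^2}$, so that
\begin{equation}\label{eq:length}
\tfrac12\ell_e^2\leq M_e\sin\alpha_e=\ell_e\sqrt{1-p^2}\leq\ell_e~.
\end{equation}
Some edge has $\ell_e\geq V^{1/3}/m$, hence
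\begin{equation}\label{eq:lower}
\sum_eM_e\geq \frac{V^{2/3}}{2m^2}~.
\end{equation}

For $\xi\in\B$, let $V(Q;\xi)$, $A_i(Q;\xi)$ and $M_e(Q;\xi)$ be the values of $V$, $A_i$ and $M_e$ after applying to $Q$ an isometry which sends $\xi$ to $0$. In terms of hyperbolic measures, and with $r=d(\xi,\cdot)$,
$$ V(Q;\xi)=\int_Q\frac1{\cosh^{4}r}~,\qquad A_i(Q;\xi)=\int_{F_i}\frac1{\cosh^{3}r}~,\qquad
M_e(Q;\xi)=\frac1{\sin\alpha_e}\int_e\frac1{\cosh^{2}r}~. $$
In particular,
\begin{equation}\label{eq:harnack}
M_e(Q;\xi)\leq \exp(2d(\xi,\xi'))\,M_e(Q;\xi')~.
\end{equation}

We also need base points beyond infinity. Let $U(Q)=\{\xi\in\R^3~|~\xi\cdot z<1\text{ for all }z\in Q\}$. This open convex set contains $\bar\B$, and it is bounded if $0$ is interior to $Q$. For $\xi\in U(Q)$, set $h=1-\xi\cdot z$, and let $Q_\xi$ be the image of $Q$ by $z\mapsto z/h$. We describe the polytope $Q_\xi$ by the vectors $(a_i-t_i\xi,t_i)$, without normalizing them. A change of variables gives
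\begin{equation}\label{eq:proj}
V(Q_\xi)=V^{h^{-4}}(Q)~,\qquad A_i(Q_\xi)=A_i^{h^{-3}}(Q)~,\qquad M_e(Q_\xi)=M_e^{h^{-2}}(Q)~.
\end{equation}
For $\xi\in\B$ we have $A_i(Q;\xi)=(1-|\xi|^2)^{3/2}A_i(Q_\xi)$.

The \emph{barycenter} of $Q$ is the point of $\HH^3$ proportional to the hyperbolic integral over $Q$ of the position vector in $\R^{3,1}$. We say that $Q$ is \emph{centered} if its barycenter is $0$, that is, if
$$ \beta(Q):=\int_Qz\,(1-|z|^2)^{-5/2}dz=0~. $$
We say that $Q$ is \emph{$r$-round} if $\{|z|\leq r\}\subset Q\subset\{|z|\leq1-r\}$. By the Blaschke selection theorem, centered polyhedra with diameter bounded above and hyperbolic volume bounded below are $r$-round for a uniform $r>0$.

\subsection{The dual surface}\label{ssc:dual}

From now on we fix a compact polyhedron $P$. Its \emph{dual surface} $X$ is the set of outward unit normals, in $\R^{3,1}$, to its support planes. It is a topological sphere made of one convex spherical polygon for each vertex of $P$. We call those polygons its \emph{cells}. Each of them is isometric to a polygon contained in an open hemisphere.

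\begin{theorem}[Hodgson--Rivin \cite{HR}]\label{tm:HR}
The cone angles of $X$ and the lengths of its closed geodesics are larger than $2\pi$. A compact polyhedron is determined by its dual surface. In particular, Theorem \ref{tm:main} holds for simple compact polyhedra.
\end{theorem}

The first assertion implies that $X$ is CAT(1), see \cite[Theorem II.5.4]{BH}. We use this only through two standard facts.

\begin{lemma}\label{lm:cat}
\begin{enumerate}
\item There is a $1$-Lipschitz map $\nu:X\to S^2$ of degree $\pm1$.
\item A closed curve in $X$ of length less than $2\pi$ is contained in a closed ball of radius less than $\pi/2$. The complement of such a ball is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a smooth point $p\in X$, and identify $T_pX$ with the tangent plane at the north pole of $S^2$. Let $r_x=d_X(p,x)$. If $r_x<\pi$, let $\nu(x)$ be the point at distance $r_x$ from the north pole, in the direction of the geodesic from $p$ to $x$. Otherwise let $\nu(x)$ be the south pole. If the triangle $pxx'$ has perimeter less than $2\pi$, angle comparison shows that $\nu(x)$ and $\nu(x')$ are at distance at most $d_X(x,x')$. If not, the path through the south pole has length $(\pi-r_x)_++(\pi-r_{x'})_+\leq d_X(x,x')$. The north pole has the single preimage $p$, near which $\nu$ is an isometry. So the degree is $\pm1$.

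(2) Let $x,x'$ cut the curve into two arcs of equal length. Every point $x''$ of the curve satisfies $d_X(x'',x)+d_X(x'',x')<\pi$. By comparison with $S^2$, it is at distance less than $\pi/2$ from the midpoint of $[x,x']$. A closed ball of radius less than $\pi/2$ is compact and contractible, so its complement is connected by Alexander duality.
\end{proof}

In each cell of $X$ choose an interior point at distance less than $\pi/2$ from every point of the cell. Any interior point close to the circumcenter will do. Join it to the vertices of the cell and to the midpoints of its sides. This realizes the barycentric subdivision $T$ of the cell decomposition of $X$.

We denote by $I$ the set of vertices of $T$, which correspond to the faces, edges and vertices of $P$, and by $E$ the set of its edges. An edge $e\in E$ is either a \emph{half-side} of a cell or a \emph{spoke}, and its length $\lambda_e$ is less than $\pi/2$. As in any barycentric subdivision, three pairwise adjacent vertices span a triangle. We write $\nu_i=\nu(i)$ for $i\in I$. The image by $\nu$ of each cell lies in an open hemisphere.

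\subsection{The relaxed problem}

A polyhedron $Q$ has \emph{type $T$} if it is compact and simple, with faces labelled by $I$ and dual triangulation $T$. For such a $Q$, let $\Phi_Q:\R^3\to\R^3$ be the map which sends each $a_i$ to $\nu_i$ and is linear on the normal cone of each vertex. Since $\nu$ sends each triangle into an open hemisphere, $\Phi_Q$ vanishes only at $0$. For the same reason its restriction to the unit sphere is homotopic, in $\R^3\setminus\{0\}$, to the composition of a homeomorphism $S^2\to X$ with $\nu$. So it has degree $\pm1$, and a reflection of $Q$ changes this sign.

\begin{definition}
\begin{itemize}
\item $\cP$ is the space of polyhedra $Q$ of type $T$ with $\deg\Phi_Q=1$. It is open in the space of $I$-tuples of unit spacelike vectors.
\item $\cM$ is the quotient of $\cP$ by orientation-preserving isometries. Equivalently, it is the quotient by $SO(3)$ of the set of centered elements of $\cP$. It is a manifold of dimension $3|I|-6=|E|$.
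\item For $\theta\in(0,\pi)^E$, $Q\in\cP$ and $\xi\in\B$, the vector $\mu^\theta(Q;\xi)\in\R^E$ is defined by
$$ \mu^\theta_e(Q;\xi)=M_e(Q;\xi)\,(\cos\alpha_e-\cos\theta_e)~. $$
We write $\mu^\theta(Q)=\mu^\theta(Q;0)$. Using centered representatives, this defines a smooth map $\mu^\theta:\cM\to\R^E$.
\item $\theta$ is \emph{admissible} if $\lambda_e<\theta_e<2\pi/3$ for all $e$. It is \emph{generic} if moreover no combination of the $\theta_e$ with integer coefficients equals $2\pi$.
\item If the faces of a compact polyhedron $Q$ are labelled by a subset of $I$, we set
$$ W(Q,\xi)=\sum_iA_i(Q_\xi)\,\nu_i\in\R^3\qquad\text{for }\xi\in U(Q)~. $$
\end{itemize}
\end{definition}

For $\xi\in\B$, the condition $W(Q,\xi)=0$ is invariant under isometries acting on the pair $(Q,\xi)$. Equation \eqref{eq:relaxed} reads $\mu^\theta=\eps\one$, where $\one=(1,\dots,1)$.

\section{Infinitesimal rigidity}

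\subsection{A Neumann problem}

\begin{lemma}\label{lm:reilly}
Let $Q$ be a simple polytope, and let $u=(u_i)$ satisfy $\sum_iA_iu_i=0$. There is a harmonic function $\phi\in H^2(Q)$ with $a_i\cdot\nabla\phi=u_i$ on $F_i$ for all $i$. If $\phi'$ is associated in the same way to $u'$, then for every affine function $w$,
$$ M^w(u,u')=-\int_Qw\;\nabla^2\phi:\nabla^2\phi'\,dz~. $$
\end{lemma}

\begin{proof}
The hypothesis on $u$ is the compatibility condition of the Neumann problem, which therefore has a solution $\phi\in H^1(Q)$. Say that a vector field $Y$ \emph{represents} $u$ if $a_i\cdot Y=u_i$ on each $F_i$. Since $Q$ is simple, constant fields represent $u$ locally, and a partition of unity gives a smooth representative $Y_0$. The field $Z=\nabla\phi-Y_0$ has divergence and curl in $L^2$, and zero normal trace. On a bounded convex domain such a field is in $H^1$ \cite[Theorem 2.17]{ABDG}. Hence $\phi\in H^2(Q)$.

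Let $Y,Y'$ be smooth fields representing $u,u'$. For small $s,s'$, the map $z\mapsto z+sY+s'Y'$ is a diffeomorphism from $Q$ to the polytope obtained by replacing $t$ with $t+su+s'u'$. The integral of $w$ over this polytope is
$$ \int_Qw(z+sY+s'Y')\det(\mathrm{Id}+s\nabla Y+s'\nabla Y')\,dz~. $$
Taking the mixed derivative at $0$, and using that $w$ is affine,
\begin{equation}\label{eq:second}
M^w(u,u')=\int_Q\Big(w\big(\dv Y\dv Y'-\tr(\nabla Y\,\nabla Y')\big)+dw(Y)\dv Y'+dw(Y')\dv Y\Big)dz~.
\end{equation}

It remains to see that \eqref{eq:second} applies to $\nabla\phi$ and $\nabla\phi'$, which are divergence-free. For this it suffices to approximate $Z$ in $H^1$ by smooth fields tangent to the faces, and by a partition of unity this is a local question. In suitable affine coordinates, $Q$ is given locally by $\zeta_1,\dots,\zeta_l\geq0$ with $l\leq3$, and the component $Z_j$ vanishes on $\{\zeta_j=0\}$ for $j\leq l$. Extend $Z$ across each plane $\{\zeta_j=0\}$, $j\leq l$, so that $Z_j$ is odd and the other components are even. The extension is in $H^1$, and convolution with radial kernels gives the approximation.
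\end{proof}

Write an arbitrary $u$ as $u_0+ct$ with $\sum_iA_i(u_0)_i=0$. The lemma and \eqref{eq:w1} give the quadratic Minkowski inequality
\begin{equation}\label{eq:mink}
M(u,u)\leq\frac{2}{3V}\Big(\sum_iA_iu_i\Big)^2~.
\end{equation}

\subsection{An integral formula}

A \emph{variation} of a polytope is the derivative $y=(y_i)$, $y_i=(\dot a_i,\dot t_i)$, of the vectors $n_i$ along a smooth family with constant combinatorics. If the polytope is simple, $y$ is arbitrary. We say that $y$ is \emph{normalized} if $\dot G_{ii}=0$ for all $i$, and \emph{horizontal} if $\sum_iA_iy_i=0$. We set
$$ \|y\|^2=\sum_iA_i|y_i|^2~,\qquad \cE(y)=\tfrac12\,\dot M:\dot G~,\qquad \Sigma(y)=\sum_eM_e|\dot G_e|~. $$
For a normalized variation, $\cE(y)=\sum_e\dot M_e\dot G_e$.

\begin{proposition}\label{pr:identity}
For every variation $y$ of a polytope $Q$,
\begin{equation}\label{eq:algebraic}
\cE(y)=-M(\dot t,\dot t)-\sum_{k=1}^3M(\dot a^k,\dot a^k)+2\sum_{k=1}^3M^{z_k}(\dot t,\dot a^k)~.
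\end{equation}
Suppose that $Q$ is simple and $y$ is horizontal. Let $\phi^0,\phi^1,\phi^2,\phi^3$ be the functions associated by Lemma \ref{lm:reilly} to $\dot t,\dot a^1,\dot a^2,\dot a^3$. Then
\begin{equation}\label{eq:identity}
\cE(y)=\int_Q\Big(\sum_{k=0}^3|\nabla^2\phi^k|^2-2\sum_{k=1}^3z_k\,\nabla^2\phi^0:\nabla^2\phi^k\Big)dz
\ \geq\ \int_Q(1-|z|)\sum_{k=0}^3|\nabla^2\phi^k|^2dz~.
\end{equation}
\end{proposition}

\begin{proof}
By symmetry, $\cE(y)=\sum_{i,j}\dot M_{ij}\langle y_i,n_j\rangle$. Differentiating the second identity of \eqref{eq:w1} gives $\sum_j\dot M_{ij}n_j=(0,2\dot A_i)-\sum_jM_{ij}y_j$. Hence
$$ \cE(y)=-2\sum_i\dot A_i\dot t_i-\sum_kM(\dot a^k,\dot a^k)+M(\dot t,\dot t)~. $$
By \eqref{eq:first} and the symmetry of second derivatives, $\dot A=M\dot t-\sum_kM^{z_k}\dot a^k$. This proves \eqref{eq:algebraic}. The equality in \eqref{eq:identity} follows from Lemma \ref{lm:reilly} with $w=1$ and $w=z_k$, and the inequality follows from the Cauchy--Schwarz inequality.
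\end{proof}

If $L$ is an endomorphism of $\R^{3,1}$, we write $Ln$ for the variation $(Ln_i)$. The next lemma shows that a variation of this form which almost preserves the angles is almost an infinitesimal isometry.

\begin{lemma}\label{lm:linear}
Let $y$ be a normalized variation of a polyhedron $Q$. Let $L$ be an endomorphism of $\R^{3,1}$, and let $S$ be its self-adjoint part for $\langle\cdot,\cdot\rangle$. Then
$$ |S|\leq C\big(\|y-Ln\|+\Sigma(y)\big)~, $$
where $C$ depends only on a lower bound for $V$.
\end{lemma}

\begin{proof}
Let $w$ be a monomial of degree at most $2$, and set $\Lambda_w(y')=\sum_{i,j}M^w_{ij}\langle y'_i,n_j\rangle$. By \eqref{eq:M}, $|\Lambda_w(y')|\leq C\|y'\|$ for all $y'$. Since $y$ is normalized, $\Lambda_w(y)=\sum_eM_e^w\dot G_e$, so $|\Lambda_w(y)|\leq\Sigma(y)$. Therefore $|\Lambda_w(Ln)|\leq C(\|y-Ln\|+\Sigma(y))$.

Now $\Lambda_w(Ln)$ is the contraction of the symmetric form $\langle S\cdot,\cdot\rangle$ with the tensor $\sum_{i,j}M^w_{ij}\,n_i\otimes n_j$. By \eqref{eq:A} and \eqref{eq:M}, the entries of this tensor are
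$$ M^w(a^k,a^l)=\int_Q\partial_k\partial_lw~,\quad M^w(t,a^k)=\int_Q(3+z\cdot\nabla)\partial_kw~,\quad M^w(t,t)=\int_Q(3+z\cdot\nabla)(2+z\cdot\nabla)w~. $$
Taking $w=1$ bounds the $tt$ entry of $\langle S\cdot,\cdot\rangle$. Taking $w=z_k$ then bounds the mixed entries, and $w=z_kz_l$ bounds the remaining ones.
\end{proof}

\subsection{A uniform estimate}

The point of the following estimate is that its constants do not depend on the sizes of the edges and faces.

\begin{proposition}\label{pr:coercive}
For every $r>0$ there are $c,C>0$ with the following property. Let $Q$ be a simple, centered, $r$-round polyhedron. Let $y$ be a normalized variation with $d\beta(y)=0$, which is orthogonal for $\|\cdot\|$ to the infinitesimal rotations about $0$. Then
$$ c\|y\|^2\leq\cE(y)+C\,\Sigma(y)^2~. $$
\end{proposition}

\begin{proof}
All constants below depend only on $r$. Since $Q$ is $r$-round, the $n_i$ are bounded and $V$ is bounded below. We write $\Sigma=\Sigma(y)$.

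We first make $y$ horizontal. Write $\sum_iA_iy_i=3V(u,\tau)$. Then $|u|\leq C\|y\|$. By \eqref{eq:w1}, $M:\dot G=-12V\tau$, so $|\tau|\leq C\Sigma$. Let $b_u=(t_iu,a_i\cdot u)_i$ be the infinitesimal hyperbolic translation with velocity $u$ at $0$. Set $y'=y-b_u$ and $y''=y'-\tau n$. By \eqref{eq:w1}, $y''$ is horizontal.

The variation $b_u$ does not change $G$, and by \eqref{eq:harnack} the derivative of $M_e$ along it is at most $2|u|M_e$ in absolute value. So $\cE(y')\leq\cE(y)+2|u|\Sigma$. Next, $G$ and $M$ are homogeneous in $n$, of degrees $2$ and $-2$. Let $\dot M'$ and $\dot V'$ denote derivatives along $y'$. Using $M:G=-6V$ and its derivative,
$$ \cE(y'')=\tfrac12(\dot M'+2\tau M):(\dot G-2\tau G)=\cE(y')+6\tau\dot V'-12V\tau^2~. $$
Since $|\dot V'|\leq C\|y\|$, we obtain
\begin{equation}\label{eq:step1}
\cE(y'')\leq\cE(y)+C\|y\|\,\Sigma~.
\end{equation}

For $f\in H^1(Q)$ with mean value $\bar f$ we have
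\begin{equation}\label{eq:trace}
\int_{\partial Q}(f-\bar f)^2\leq\frac1r\int_Q\dv\big((f-\bar f)^2z\big)\leq C\int_Q|\nabla f|^2~,
\end{equation}
by the Poincar\'e inequality for convex domains. Apply this to the partial derivatives of the functions $\phi^k$ associated to $y''$. Their boundary conditions and \eqref{eq:identity} show that $y''$ is within $C\cE(y'')^{1/2}$, for $\|\cdot\|$, of a variation which is a linear function of the $a_i$. Hence there is an endomorphism $L$ with $\|y-Ln\|^2\leq C\cE(y'')$.

Set $\Delta=\|y-Ln\|+\Sigma$. By Lemma \ref{lm:linear}, $y$ is within $C\Delta$ of an infinitesimal isometry, which is the sum of a rotation about $0$ and of some $b_{u'}$. The linear map $d\beta$ is bounded for $\|\cdot\|$, and it vanishes on $y$ and on rotations. Moreover $d\beta(b_{u'})$ is $u'$ times the hyperbolic integral of $\cosh d(0,\cdot)$ over $Q$. So $|u'|\leq C\Delta$. As $y$ is orthogonal to rotations, $\|y\|\leq C\Delta$. Thus $c\|y\|^2\leq\cE(y'')+\Sigma^2$, and the result follows from \eqref{eq:step1} and Young's inequality.
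\end{proof}

In particular $(G_e)_{e\in E}:\cM\to\R^E$ is a local diffeomorphism, and we use it to orient $\cM$. The norm $\|\cdot\|$ is an $SO(3)$-invariant Riemannian metric on the set of centered elements of $\cP$. We give $\cM$ the quotient metric.

\begin{lemma}\label{lm:rigid}
For every $r>0$ there are $\eta,C>0$ with the following property. Let $\theta\in(0,\pi)^E$, and let $Q\in\cP$ be centered and $r$-round, with $0<\mu^\theta_e(Q)\leq\eta$ for all $e$. Then $d\mu^\theta:T_Q\cM\to\R^E$ is an orientation-preserving isomorphism, and
\begin{equation}\label{eq:expanding}
\|y\|^2\leq C\sum_e\Big(d\sqrt{\mu^\theta_e}\,(y)\Big)^2\qquad\text{for all }y\in T_Q\cM~.
\end{equation}
\end{lemma}

\begin{proof}
Write $\mu=\mu^\theta$, $q_e=\dot G_e/(G_e-\cos\theta_e)$ and $p_e=\dot\mu_e/\mu_e=\dot M_e/M_e+q_e$. Then
$$ \cE(y)=\sum_e\mu_e(p_e-q_e)q_e~,\qquad \Sigma(y)^2=\Big(\sum_e\mu_e|q_e|\Big)^2\leq|E|\,\eta\sum_e\mu_eq_e^2~. $$
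For $\eta$ small enough, Proposition \ref{pr:coercive} gives
$$ c\|y\|^2\leq\sum_e\mu_e\big(p_eq_e-\tfrac12q_e^2\big)\leq\tfrac12\sum_e\mu_ep_e^2~. $$
This is \eqref{eq:expanding}, and it shows that $d\mu^\theta$ is invertible. Now keep $Q$ fixed and decrease $\theta$ linearly to $(\alpha_e)$. The differential stays invertible and ends at $(M_e\,dG_e)_e$, which preserves orientation.
\end{proof}

\subsection{The local theorem}

For compact polyhedra the next statement is the theorem of \cite{MM,Mon,Wei13}. We prove it here because we also need it in the presence of ideal vertices.

\begin{proposition}\label{pr:local}
Let $Q$ be a polyhedron with $m$ edges. On the space of polytopes with the same combinatorics, the map given by the dihedral angles is a submersion at $Q$. The kernel of its differential consists of the infinitesimal isometries.
\end{proposition}

\begin{proof}
By the Legendre--Steinitz theorem (see \cite{RSZ}), this space is a smooth manifold of dimension $m+6$. So it suffices to determine the kernel. Let $y$ be a normalized variation with all $\dot G_e=0$. Then $M:\dot G=0$, so $\sum_iA_i\dot t_i=0$. After subtracting some $b_u$ we may assume that $y$ is horizontal. Clearly $\cE(y)=0$.

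Decreasing $t$ slightly and generically gives simple polytopes $Q_j\subset Q$ converging to $Q$. Choose horizontal variations $y^j$ of $Q_j$ converging to $y$. The right-hand side of \eqref{eq:algebraic} is continuous in $(Q,y)$, so $\cE(y^j)\to0$. Fix $\rho<1$ such that $\{|z|<\rho\}$ meets every face of $Q$. By \eqref{eq:identity}, the Hessians of the functions associated to $y^j$ tend to $0$ in $L^2(Q_j\cap\{|z|<\rho\})$. Inequality \eqref{eq:trace} holds uniformly on those convex sets, with an interior point in place of the origin. So the distance from $y^j$ to the space of linear functions of the $a_i$ tends to $0$. Hence $y=Ln$ for some $L$, and $L$ is an infinitesimal isometry by Lemma \ref{lm:linear}.
\end{proof}

\section{Properness}

\subsection{Properness for fixed $\eps$}

We use the following result, which we state only for triangulations.

\begin{theorem}[Lov\'asz--Schrijver \cite{LS}, Lov\'asz \cite{Lov}]\label{tm:LS}
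Consider a simplicial triangulation of the sphere and a symmetric matrix indexed by its vertices. Suppose that the off-diagonal entries are positive on edges and zero elsewhere, and that there is exactly one positive eigenvalue, counted with multiplicity. Then the kernel has dimension at most $3$. If $a^1,a^2,a^3$ is a basis of the kernel, the vectors $(a^1_i,a_i^2,a_i^3)$ attached to the three vertices of any triangle are linearly independent.
\end{theorem}

\begin{lemma}\label{lm:proper}
Let $(Q_k)$ be a sequence in $\cP$, and let $(\theta^k)$ converge to an admissible $\theta$. Suppose that $V(Q_k)$ is bounded below by a positive constant, and that $\mu^{\theta^k}(Q_k)$ stays in a compact subset of $(0,\infty)^E$. Then a subsequence of $(Q_k)$ converges in $\cP$.
\end{lemma}

\begin{proof}
We have $\alpha_e<\theta^k_e$, and $M_e$ is bounded below. It is also bounded above. Indeed $M_e\to\infty$ would force $\alpha_e\to\theta_e$, and also $\sin\alpha_e\to0$ by \eqref{eq:length}. After extraction, the $M_e$, the $\alpha_e$ and the vertices converge. The $Q_k$ then converge to a polytope $Q\subset\bar\B$. Call an edge \emph{long} if $\lim\ell_e>0$. By \eqref{eq:length}, this is equivalent to $\lim\alpha_e>0$.

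We claim that $Q\subset\B$. If not, since the $1$-skeleton is connected, there is a vertex $x_k$ which tends to $\partial\B$ and is an endpoint of a long edge. Its three exterior angles are the sides of the spherical triangle polar to its link. Let $\alpha_1>0,\alpha_2,\alpha_3$ be their limits. By the triangle inequality we may assume that $\alpha_2>0$. The two corresponding edges are long, so they meet a fixed compact subset of $\HH^3$, and the hyperbolic angle between them at $x_k$ tends to $0$. The angle of the polar triangle between the first two sides therefore tends to $\pi$. As $\alpha_1+\alpha_2+\alpha_3<2\pi$, this gives $\alpha_3=\alpha_1+\alpha_2$. So the third edge is long too, and by symmetry $\alpha_1=\alpha_2+\alpha_3$. This is absurd.

The $n_i$ are therefore bounded, and we may assume that they converge. By \eqref{eq:w1} the diagonal entries of $M$ converge as well. The limit matrix has at most one positive eigenvalue by \eqref{eq:mink}, and at least one because $M(t,t)=6V$. Its kernel contains the limits of $a^1,a^2,a^3$. These are independent, by \eqref{eq:A} applied to $w=z_1,z_2,z_3$. By Theorem \ref{tm:LS}, the limits of the three vectors $a_i$ at any vertex are independent. In particular all edges are long, since $\ell_e=M_e|a_i\times a_j|$.

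Each face of $Q_k$ thus converges to a non-degenerate polygon whose sides lie in edges of $Q$, that is, to a face of $Q$. Distinct faces have distinct limits, and the three faces at a vertex converge to faces which fill a neighborhood of the limit vertex in $\partial Q$. So $Q$ has type $T$, and $Q_k\to Q$ in $\cP$.
\end{proof}

\subsection{Limits as $\eps\to0$}

\begin{definition}
A \emph{limiting sequence} for $\theta\in(0,\pi)^E$ is a sequence $(Q_k)$ in $\cP$ such that:
\begin{itemize}
\item $\mu^{\theta^k}(Q_k)\to0$ for some sequence $\theta^k\to\theta$,
\item each vertex of $Q_k$ converges in $\bar\B$, and the convex hull $Q$ of the limits has non-empty interior.
\end{itemize}
We call the polyhedron $Q$ its limit.
\end{definition}

\begin{lemma}\label{lm:limit}
Let $(Q_k)$ be a limiting sequence for $\theta$, with limit $Q$.
\begin{enumerate}
\item The limit of the $1$-skeleton of $Q_k$ is contained in the $1$-skeleton of $Q$. Each face of $Q$ is the limit of exactly one face of $Q_k$, and the other faces of $Q_k$ converge to segments or points.
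\item Let $p$ be a point of an edge of $Q$ which is not a limit of vertices. The exterior angle of this edge is the sum of the $\theta_e$, over the edges $e$ of $Q_k$ whose limit contains $p$.
\item If $\theta$ is generic, then $Q$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call an edge long if $\lim\ell_e>0$. For a long edge, $M_e$ is bounded below by \eqref{eq:length}, so $\alpha_e\to\theta_e\in(0,\pi)$. Its limit then lies in two distinct support planes of $Q$, hence in an edge of $Q$. Since the $1$-skeleton is connected, every limit of vertices is an endpoint of the limit of a long edge. This proves the first assertion. The limits of the faces cover $\partial Q$. Those of dimension $2$ have disjoint interiors and have their boundary in the $1$-skeleton of $Q$, so they are the faces of $Q$.

(2) Intersect with the hyperbolic plane orthogonal to the edge at $p$. The sections of the $Q_k$ are convex polygons which converge to the section of $Q$. Their vertices near $p$ lie on the edges in the statement. Those edges are long and become orthogonal to the plane, so the exterior angles of the sections at those vertices tend to the $\theta_e$. Their sum tends to the exterior angle of the limit section at $p$.

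(3) At an ideal vertex the exterior angles would add up to $2\pi$. By (2) this contradicts genericity.
\end{proof}

By (1), the faces of $Q$ inherit labels in $I$. If $Q$ is compact, then $W(Q_k,\cdot)\to W(Q,\cdot)$ uniformly on compact subsets of $U(Q)$, by \eqref{eq:proj} and because $|a_i|\geq1$.

\begin{corollary}\label{cr:diam}
Let $\theta$ be generic and let $v_0>0$. There are $\eta,R>0$ such that, if $Q\in\cP$ and $\xi\in\B$ satisfy $|\mu^\theta(Q;\xi)|\leq\eta$ and $V(Q;\xi)\geq v_0$, then $\diam Q<R$.
\end{corollary}

\begin{proof}
Otherwise, moving the base points to $0$ and extracting, we would obtain a limiting sequence with a non-compact limit.
\end{proof}

\subsection{A lower bound on the volume}

For admissible $\theta$, set
$$ \sigma(\theta)=\min_e(\cos\lambda_e-\cos\theta_e)>0~,\qquad v(\theta)=\Big(\frac{\sigma(\theta)}{6|E|^2}\Big)^3~. $$
Both are non-decreasing in each $\theta_e$.

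\begin{lemma}\label{lm:winter}
Let $\theta$ be admissible, $Q\in\cP$ and $\xi\in U(Q)$. Then
\begin{equation}\label{eq:winter}
\sigma(\theta)\sum_eM_e(Q_\xi)\leq3(1-|\xi|^2)V(Q_\xi)+\frac{|W(Q,\xi)|^2}{3V(Q_\xi)}+\sum_eM_e(Q_\xi)(\cos\alpha_e-\cos\theta_e)~.
\end{equation}
In particular, with $V=V(Q)$,
\begin{equation}\label{eq:gap}
3V^{2/3}\big(v(\theta)^{1/3}-V^{1/3}\big)\leq\frac{|W(Q,0)|^2}{3V}+\sum_e\mu^\theta_e(Q)~.
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be the matrix of $Q_\xi$, and $G$ the matrix of $Q$. By \eqref{eq:w1} applied to $Q_\xi$, the vectors $a^k-\xi_kt$ are in the kernel of $M$. Hence
$$ M:G=(|\xi|^2-1)M(t,t)=-6(1-|\xi|^2)V(Q_\xi)~. $$
Applying \eqref{eq:mink} to the three coordinates of the $\nu_i$ gives
$$ \sum_{i,j}M_{ij}\,\nu_i\cdot\nu_j\leq\frac{2|W(Q,\xi)|^2}{3V(Q_\xi)}~. $$
Subtract the first relation from the second. The diagonal terms cancel because $|\nu_i|^2=G_{ii}=1$, and each edge appears twice. Since $\nu$ is $1$-Lipschitz, $\nu_i\cdot\nu_j\geq\cos\lambda_e\geq\cos\theta_e+\sigma(\theta)$ for $e=ij$. This proves \eqref{eq:winter}. Taking $\xi=0$ and using \eqref{eq:lower} gives \eqref{eq:gap}.
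\end{proof}

\subsection{The equation for the base point}

If a continuous map from an oriented $N$-manifold to $\R^N$ has compact zero set, its \emph{degree} means its Brouwer degree over $0$. It is invariant under homotopies whose total zero set is compact.

Let $(Q_k)$ be a limiting sequence with limit $Q$, and let $x$ be a limit of vertices. Let $D_x\subset X$ be the union of the closed triangles of $T$ dual to the vertices of $Q_k$ which tend to $x$. Let $J_x\subset I$ consist of the vertices of $D_x$, together with the labels of the faces of $Q$ containing $x$.

\begin{lemma}\label{lm:degW}
Suppose that $Q$ is compact, that $0$ is interior to $Q$, and that each set $\nu(J_x)$ lies in an open hemisphere. Then $W(Q,\cdot):U(Q)\to\R^3$ has compact zero set and degree $1$.
\end{lemma}

\begin{proof}
It suffices to show that, for $k$ large and $\xi\in U(Q)$ close to $\partial U(Q)$, the segment from $W(Q,\xi)$ to $\Phi_{Q_k}(\xi)$ avoids $0$. Suppose that this fails along a subsequence, at points $\xi_k\to\xi_*\in\partial U(Q)$. Let $x_k$ be a vertex of $Q_k$ whose normal cone contains $\xi_k$. We may assume that $x_k$ is dual to a fixed triangle of $T$. Its limit $x$ satisfies $\xi_*\cdot x=\max_{z\in Q}\xi_*\cdot z=1$.

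By definition, $\Phi_{Q_k}(\xi_k)$ is a non-trivial combination of the $\nu_i$, $i\in J_x$, with non-negative coefficients. On the other hand, \eqref{eq:w1} for $Q_\xi$ reads $\sum_iA_i(Q_\xi)(a_i-t_i\xi)=0$, where the sum is over the faces of $Q$. Therefore
$$ \sum_iA_i(Q_\xi)(t_i-a_i\cdot x)=(1-\xi\cdot x)\sum_iA_i(Q_\xi)t_i~. $$
So for $\xi=\xi_k$ the weights $A_i(Q_\xi)/\sum_jA_j(Q_\xi)$ of the faces not containing $x$ tend to $0$. For large $k$, both $W(Q,\xi_k)$ and $\Phi_{Q_k}(\xi_k)$ thus lie in an open half-space containing $\nu(J_x)$ and bounded by a plane through $0$. This is a contradiction.
\end{proof}

Given $v_0>0$, we set $\Omega(Q)=\{\xi\in\B~|~V(Q;\xi)>v_0\}$.

\begin{lemma}\label{lm:index}
Let $\theta$ be generic, and let $0<v_0<v(\theta)$. Let $(Q_k)$ be a limiting sequence with $\mu^\theta(Q_k)\to0$, whose limit $Q$ contains $0$ in its interior. Suppose that $W(Q,\cdot)$ vanishes somewhere in $U(Q)$. Then, for $k$ large, the restriction of $W(Q_k,\cdot)$ to $\Omega(Q_k)$ has compact zero set and degree $1$.
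\end{lemma}

\begin{proof}
The limit $Q$ is compact by Lemma \ref{lm:limit}(3). We first check the hypothesis of Lemma \ref{lm:degW}.

Let $x$ be a limit of vertices. Take a circular cone with apex $0$ around the ray through $x$. Choose it so narrow that it contains no other limit of vertices, and meets only those edges of $Q$ which contain $x$. For large $k$, its boundary cuts $\partial Q_k$ along a closed curve which avoids the vertices. The faces and edges crossed by this curve define a closed edge path $\gamma$ in $T$. This path contains the frontier of $D_x$ and the labels of all faces of $Q$ containing $x$.

By Lemma \ref{lm:limit}(2), the sum of the $\theta_e$ along $\gamma$ is the sum of the exterior angles of $Q$ at $x$ if $x$ is a vertex of $Q$. It is twice an exterior angle if $x$ is interior to an edge. In both cases it is less than $2\pi$. Since $\lambda_e<\theta_e$, Lemma \ref{lm:cat}(2) gives a closed ball $B\supset\gamma$ of radius less than $\pi/2$, and $\nu(B)$ lies in an open hemisphere.

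The set $X\setminus B$ is connected and avoids the frontier of $D_x$. So it is either contained in the interior of $D_x$ or disjoint from $D_x$. The label of a face of $Q$ is not interior to $D_x$, since that face does not shrink to $x$. In the first case all those labels would thus lie in $B$, and $W(Q,\cdot)$ could not vanish. Hence $D_x\subset B$, and $J_x\subset B$. By Lemma \ref{lm:degW}, $W(Q,\cdot)$ has compact zero set and degree $1$ on $U(Q)$.

Next let $\xi$ be a zero of $W(Q,\cdot)$, and apply \eqref{eq:winter} to $(Q_k,\xi)$. By \eqref{eq:proj}, the ratios $M_e((Q_k)_\xi)/M_e(Q_k)$ are bounded above and below. So the last two terms tend to $0$, while the left-hand side is bounded below by \eqref{eq:lower}. Hence $|\xi|<1$. Move $\xi$ to $0$ by an isometry, apply \eqref{eq:gap} to the images of the $Q_k$, and let $k\to\infty$ using \eqref{eq:harnack}. This gives $V(Q;\xi)\geq v(\theta)>v_0$.

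The zero set of $W(Q,\cdot)$ is thus a compact subset of $\Omega(Q)$. The sets $\Omega(Q_k)$ lie in a fixed compact subset of $\B$, on which $W(Q_k,\cdot)$ and $V(Q_k;\cdot)$ converge uniformly. The conclusion follows from the stability of the degree.
\end{proof}

\section{Proofs of the main results}

\subsection{The deformation space}

Fix a generic $\theta^0$ and a number $v_0\in(0,v(\theta^0))$. Choose a generic $\theta^1\in(\pi/2,2\pi/3)^E$ with $\theta^1_e\geq\theta^0_e$ for all $e$, and let $\theta^s=(1-s)\theta^0+s\theta^1$ for $s\in[0,1]$. Each $\theta^s$ is admissible and $v(\theta^s)\geq v(\theta^0)$. Let $R$ be any number larger than the diameter bounds given by Corollary \ref{cr:diam} for $\theta^0$ and $\theta^1$.

We represent the points of $\cM$ by centered polyhedra. We fix the rotation by requiring, for two chosen adjacent labels $i,j$, that the Gram--Schmidt process turns $(a_i,a_j)$ into the first two coordinate vectors. Then $\cM\times\B$ is the space of pairs $(Q,\xi)$ up to orientation-preserving isometry, and it has the product orientation. Let
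$$ \Omega=\{(Q,\xi)\in\cM\times\B~|~V(Q;\xi)>v_0\}~, $$
and for $\eps>0$ define
$$ \cF_s:\Omega\to\R^E\times\R^3~,\qquad \cF_s(Q,\xi)=\big(\mu^{\theta^s}(Q;\xi)-\eps\one,\ W(Q,\xi)\big)~. $$

\begin{lemma}\label{lm:homotopy}
For $\eps$ small, the maps $\cF_s$ have compact zero sets, and $\deg\cF_0=\deg\cF_1$.
\end{lemma}

\begin{proof}
Take a sequence of zeros, with converging parameters $s$, and move the base points to $0$. By Lemma \ref{lm:proper}, a subsequence converges to a solution of the same equations with $V\geq v_0$. For $\eps$ small, \eqref{eq:gap} excludes $V=v_0$. So the total zero set of the homotopy is compact.
\end{proof}

\subsection{The degree counts polyhedra}

For $s\in\{0,1\}$, let $Z_s(\eps)$ be the set of $Q\in\cM$ such that
$$ \mu^{\theta^s}(Q)=\eps\one~,\qquad\diam Q<R~,\qquad W(Q,\cdot)\text{ vanishes somewhere in }\Omega(Q)~. $$

\begin{lemma}\label{lm:count}
For $s\in\{0,1\}$ and $\eps$ small, $Z_s(\eps)$ is finite and has $\deg\cF_s$ elements.
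\end{lemma}

\begin{proof}
Write $\theta=\theta^s$. By Corollary \ref{cr:diam}, the zeros of $\cF_s$ lie in $\Omega_R=\Omega\cap\{\diam Q<R\}$. On the closure of $\Omega_R$, the polyhedron $Q$ lies within distance $R$ of $0$ and $V(Q;\xi)\geq v_0$. So $d(0,\xi)\leq R'$ there, for some $R'$ depending only on $R$ and $v_0$. Consider the homotopy
$$ (Q,\xi)\mapsto\big(\mu^\theta(Q;\tau\xi)-\eps\one,\ W(Q,\xi)\big)~,\qquad\tau\in[0,1]~. $$
By \eqref{eq:harnack}, its zeros in the closure of $\Omega_R$ satisfy $\eps\exp(-2R')\leq\mu^\theta_e(Q;\xi)\leq\eps\exp(2R')$. They form a compact set by Lemma \ref{lm:proper}. For $\eps$ small they avoid the boundary of $\Omega_R$, by \eqref{eq:gap} and Corollary \ref{cr:diam}. So $\deg\cF_s$ is the degree on $\Omega_R$ of
\begin{equation}\label{eq:split}
(Q,\xi)\mapsto\big(\mu^\theta(Q)-\eps\one,\ W(Q,\xi)\big)~.
\end{equation}

The set $Z_s(\eps)$ is the projection of the zero set of \eqref{eq:split}, so it is compact. Its elements have diameter less than $R$ and hyperbolic volume larger than $v_0$. They are therefore $r$-round, with $r$ independent of $\eps$. By Lemma \ref{lm:rigid}, $\mu^\theta$ is an orientation-preserving local diffeomorphism at each of them. Hence $Z_s(\eps)$ is finite, and
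$$ \deg\cF_s=\sum_{Q\in Z_s(\eps)}\deg\big(W(Q,\cdot)|_{\Omega(Q)}\big)~. $$

Finally, every term equals $1$ when $\eps$ is small. Otherwise we could extract from the counterexamples a limiting sequence, with $\eps\to0$. Its limit $Q$ would be $r$-round, and $W(Q,\cdot)$ would vanish within distance $R'$ of $0$. This contradicts Lemma \ref{lm:index}.
\end{proof}

\subsection{The degree is at most one}

\begin{proposition}\label{pr:unique}
For $\eps$ small, $Z_0(\eps)$ has at most one element.
\end{proposition}

\begin{proof}
By Lemmas \ref{lm:homotopy} and \ref{lm:count}, it suffices to prove this for $Z_1(\eps)$. Let $\eps_k\to0$ and $Q_k\in Z_1(\eps_k)$. After extraction this is a limiting sequence for $\theta^1$, with a compact limit $Q$.

All $\theta^1_e$ are larger than $\pi/2$, so the sum in Lemma \ref{lm:limit}(2) has exactly one term. Thus adjacent faces of $Q$ have labels which are adjacent in $T$, and their exterior angle is the corresponding $\theta^1_e$. The exterior angles at a vertex add up to less than $2\pi$, so $Q$ is simple. The three labels at a vertex are pairwise adjacent, so they span a triangle of $T$. The dual triangulation of $Q$ is therefore a subcomplex of $T$. Being a sphere, it is all of $T$.

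Hence $Q_k\to Q$ in $\cM$, and $Q$ has exterior angles $\theta^1$. By Theorem \ref{tm:HR}, there is only one such point in $\cM$. The differential of $\mu^{\theta^1}$ at this point is $(M_e\,dG_e)_e$, so $\mu^{\theta^1}$ is injective near it. Any two sequences $Q_k,Q'_k\in Z_1(\eps_k)$ must therefore agree for large $k$.
\end{proof}

\subsection{Solutions close to a given polyhedron}

Let $\theta^*_e=\lambda_e$ if $e$ is a half-side, and $\theta^*_e=\pi/2$ if $e$ is a spoke. For each small $\delta>0$, choose a generic $\theta(\delta)$ with $\theta^*_e<\theta_e(\delta)<\theta_e^*+\delta$ for all $e$.

\begin{lemma}\label{lm:near}
Let $P'$ be a centered compact polyhedron with the same combinatorics and dihedral angles as $P$, its faces being labelled accordingly. After replacing $P'$ by its mirror image if necessary, the following holds.
\begin{enumerate}
\item $W(P',\cdot):U(P')\to\R^3$ has compact zero set and degree $1$.
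\item For $\delta$ small and $0<\eps\leq\delta$, there is a centered $Q_{\delta,\eps}\in\cP$ with $\mu^{\theta(\delta)}(Q_{\delta,\eps})=\eps\one$. As $\delta\to0$, uniformly in $\eps$, $Q_{\delta,\eps}$ converges to $P'$, and each face of $P'$ is the limit of the face of $Q_{\delta,\eps}$ with the same label.
\end{enumerate}
\end{lemma}

\begin{proof}
Subdivide the dual surface of $P'$ as in Section \ref{ssc:dual}. This gives, for each edge and each vertex of $P'$, a support plane $\{a_i\cdot z=t_i\}$ which touches $P'$ exactly there. Replace $t_i$ by $t_i-\rho$ for the vertices and by $t_i-\rho^2$ for the edges. For small $\rho>0$, this truncates first the vertices and then what remains of the original edges. The result is a polyhedron $P'_\rho$ of type $T$. Up to a reflection it lies in $\cP$. We center it by an isometry which tends to the identity as $\rho\to0$.

As $\rho\to0$, an edge of $P'_\rho$ dual to a half-side has $M_e$ bounded and $\alpha_e\to\lambda_e$. This is where we use that $P$ and $P'$ have the same dihedral angles. An edge dual to a spoke has $\ell_e\to0$ and a limit angle in $(0,\pi/2)$, so that $M_e\to0$. Thus the $P'_\rho$ give a limiting sequence for $\theta^*$. The limits of vertices are the vertices $x$ of $P'$, and $J_x$ lies in the corresponding cell of $X$. So (1) follows from Lemma \ref{lm:degW}.

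For (2), write $\mu=\mu^{\theta(\delta)}$. The constants $C$ below do not depend on $\delta$ or $\eps$. Choose $\rho$ so small that $0<\mu_e(P'_\rho)\leq C\delta$ for all $e$, and that the symmetric difference $P'_\rho\triangle P'$ has Euclidean volume at most $\delta$. Define a path in $(0,\infty)^E$ by
$$ \sqrt{m_e(\tau)}=(1-\tau)\sqrt{\mu_e(P'_\rho)}+\tau\sqrt\eps~,\qquad\tau\in[0,1]~. $$
On convex bodies, the volume of the symmetric difference defines the Hausdorff topology \cite{SW}. So there is $r>0$ such that a polyhedron $Q$ is $r$-round whenever $Q\triangle P'$ has volume at most $r$.

By Lemma \ref{lm:rigid}, we can start lifting $m$ to a path $Q(\tau)$ of centered polyhedra, orthogonal to rotations, with $Q(0)=P'_\rho$ and $\mu(Q(\tau))=m(\tau)$. As long as $Q(\tau)$ is $r$-round, its velocity satisfies $\|y\|\leq C\sqrt\delta$ by \eqref{eq:expanding}. Its boundary sweeps out Euclidean volume at the rate
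$$ \sum_i\frac1{|a_i|}\int_{F_i}|\dot t_i-\dot a_i\cdot z|\leq C\|y\|~. $$
So $Q(\tau)\triangle P'$ has volume at most $C\sqrt\delta$, and for $\delta$ small the lift stays $r$-round. By Lemma \ref{lm:proper} it stays in a compact subset of $\cP$, so it extends to $\tau=1$. We set $Q_{\delta,\eps}=Q(1)$.

It remains to follow the labels. Any sequence of polyhedra taken from those paths, with $\delta\to0$, has a subsequence which is a limiting sequence for $\theta^*$ with limit $P'$. Take a ray from $0$ through an interior point of a face of $P'$. By Lemma \ref{lm:limit}(1), for $\delta$ small it meets no edge of any $Q(\tau)$. The label of the face which it crosses is therefore constant along the path. By Lemma \ref{lm:limit}(1) again, this face converges to the given face of $P'$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{tm:main}]
Suppose first that $P$ and $P'$ are compact. Center them, and apply Lemma \ref{lm:near} to each of them. The data $X$, $T$, $\nu$ and $\theta(\delta)$ are those of $P$ in both cases. We obtain polyhedra $Q_{\delta,\eps}$ close to $P$ and $Q'_{\delta,\eps}$ close to $P'$.

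As $\delta\to0$, $W(Q_{\delta,\eps},\cdot)$ converges to $W(P,\cdot)$ on compact subsets of $U(P)$, uniformly in $\eps$. By Lemma \ref{lm:near}(1), there are a compact set $K\subset U(P)$ and a number $c<1$ with the following property. For $\delta$ small and all $\eps\leq\delta$, $W(Q_{\delta,\eps},\cdot)$ has a zero in $K$, and $\xi\cdot z\leq c$ for $\xi\in K$ and $z\in Q_{\delta,\eps}$. The same holds for $P'$.

Fix such a $\delta$. Take $\theta^0=\theta(\delta)$, and take $R$ larger than the diameters of all the $Q_{\delta,\eps}$ and $Q'_{\delta,\eps}$. Choose $\eps_k\to0$ such that $(Q_{\delta,\eps_k})$ and $(Q'_{\delta,\eps_k})$ are limiting sequences for $\theta^0$. By the previous paragraph, both satisfy the hypotheses of Lemma \ref{lm:index}. So for large $k$ both polyhedra define points of $Z_0(\eps_k)$. By Proposition \ref{pr:unique} those points are equal, and $Q_{\delta,\eps_k}$ and $Q'_{\delta,\eps_k}$ have the same matrix $G$.

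Now let $\delta\to0$. By Lemma \ref{lm:near}(2), the entries of this matrix indexed by the faces of $P$ converge both to the matrix $G$ of $P$ and to that of $P'$. So the two matrices are equal, and an isometry sends each face of $P$ to the corresponding face of $P'$.

In general, by Proposition \ref{pr:local}, for small $s>0$ there are polytopes $P_s\to P$ and $P'_s\to P'$ with the same combinatorics as $P$ and with exterior angles $\alpha_e-s$. The sum of those angles at each vertex is less than $2\pi$, so $P_s$ and $P'_s$ are compact polyhedra. By the first part they have the same matrix $G$, and we let $s\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:main}]
The map is a local diffeomorphism by Proposition \ref{pr:local}, and it is injective by Theorem \ref{tm:main}.
\end{proof}

\end{document}
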